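\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[Uniformly RC-positive K\"ahler metrics]{Uniformly RC-positive K\"ahler metrics on rationally connected manifolds}
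\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a rationally connected projective manifold of dimension at least three, every K\"ahler class contains a K\"ahler metric with uniformly RC-positive curvature. This strengthens a theorem of Qing, Sun and Zhou, whose metric is only Hermitian. Together with results of Yang and Zhang, it shows in all dimensions that a compact K\"ahler manifold is projective and rationally connected exactly when it carries a uniformly RC-positive K\"ahler metric.
\end{abstract}

\keywords{Rational connectedness, RC-positivity, K\"ahler metrics.}
\subjclass[2020]{32Q10, 32Q15, 14M22, 53C55}
\maketitle

\section{Introduction}

Fano manifolds are the compact complex manifolds that carry a K\"ahler metric of positive Ricci curvature. One would like a similar description of the larger class of rationally connected manifolds, the projective manifolds in which any two points lie on a rational curve. Yang \cite{Yan18,Yan20} introduced a curvature condition suited to this class.

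\begin{definition}
A Hermitian metric on a complex manifold $X$, with Chern curvature $R$, is \emph{uniformly RC-positive} if each $T_qX$ contains a vector $u$ such that
$$R(u,\bar u,v,\bar v)>0\quad\text{for all } v\in T_qX\setminus\{0\}.$$
\end{definition}

By \cite{Yan20}, a compact K\"ahler manifold that carries such a Hermitian metric is projective and rationally connected. Li--Zhang--Zhang \cite[Theorem 1.7]{LZZ25} characterized rational connectedness by the weaker condition of positive mean curvature. The converse of Yang's theorem was then proved by Qing, Sun and Zhou.

\begin{theorem}[\cite{QSZ26}]\label{thm:QSZ}
Every rationally connected projective manifold carries a uniformly RC-positive Hermitian metric.
\end{theorem}

See \cite{Wu26,CW26} for related positivity notions. The metric in Theorem~\ref{thm:QSZ} comes from a global conformal change, an operation that destroys the K\"ahler condition. Our main result is that the metric can nevertheless be taken K\"ahler, and that its class can be prescribed.

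\begin{theorem}[=Theorem~\ref{thm:main'}]\label{thm:main}
Let $X$ be a rationally connected projective manifold of dimension $n\geq3$. Then every K\"ahler class on $X$ contains a uniformly RC-positive K\"ahler metric.
\end{theorem}

\begin{corollary}\label{cor:main}
For a compact connected K\"ahler manifold $X$ of dimension $n\geq1$, the following are equivalent:
\begin{enumerate}
\item $X$ is projective and rationally connected.
\item $X$ carries a uniformly RC-positive K\"ahler metric.
\item $X$ carries a K\"ahler metric $g$ and a Hermitian metric $\alpha$ with $i\Lambda_\alpha\Theta_{TX,g}>0$.
\end{enumerate}
\end{corollary}

\begin{remark}
A K\"ahler metric of positive holomorphic sectional curvature is uniformly RC-positive \cite[Theorem 5.1]{Yan20}. Zhang \cite{Zha26} constructed such metrics on iterated point blow-ups of projective toric manifolds, hence on all rational surfaces. The case $n=2$ of Corollary~\ref{cor:main} is therefore due to him. Our method needs $n\geq3$, and we do not decide whether the K\"ahler class can be prescribed on a surface.
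\end{remark}

\begin{remark}
The analogous K\"ahler statement for uniruledness is false. In each dimension $n\geq3$, Sha and Wang \cite{SW26} found a uniruled manifold on which all K\"ahler metrics have negative total scalar curvature.
\end{remark}

As in \cite{QSZ26}, rational connectedness enters through an embedded very free curve and its deformations. In place of the conformal change we use a sequence of surgeries on the potential. First we make the metric uniformly RC-positive outside finitely many points, at each of which it degenerates mildly in a single direction. This is possible on any compact K\"ahler manifold. Then we move each degenerate point along a holomorphic disc to the very free curve and split it into many points. Each of these is removed by shrinking the metric along an ample line subbundle over one deformation of the curve.

Section~\ref{sec:pre} collects curvature formulas. Section~\ref{sec:sinks} introduces the singularities that we allow, and Section~\ref{sec:model} builds a local model. Section~\ref{sec:points} achieves positivity outside finitely many points. Section~\ref{sec:channels} treats surgery along curves, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}.

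\section{Preliminaries}\label{sec:pre}

Throughout, $n\geq3$. Constants $C_n$ depend only on $n$. Constants $C$ may depend on the data already fixed, but not on the parameter being sent to its limit.

\subsection{Curvature}
A potential of $g$ is a local function $\phi$ with $g_{i\bar j}=\phi_{i\bar j}$. We only ever change a metric by adding a global function to its potentials, so the class is preserved. For a $(1,0)$-vector $u$, we write $f_u$ and $f_{u\bar u}$ for the derivative and the Levi form of $f$, and $R(u)$ for the Hermitian form $R(u,\bar u,\cdot,\cdot)$. We call $u$ \emph{good} if $R(u)>0$, and abbreviate ``uniformly RC-positive'' to URC. On compact sets this condition is open in the $C^4$ topology of potentials, so $C^4$-small terms can be cut off.

If $G$ is the Gram matrix of a holomorphic frame along a holomorphic disc with velocity $u$, then
\begin{equation}\label{eq:R}
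R(u)=-\partial\bar\partial G+\partial G\,G^{-1}\,\bar\partial G.
\end{equation}
We use three consequences.
\begin{itemize}
\item[(R1)] In normal coordinates for $g$, the metric $g-(\Psi_{i\bar j})$ has bisectional curvature at least $R^g(u,\bar u,v,\bar v)+\Psi_{u\bar uv\bar v}$.
\item[(R2)] Let $G=G^0+E$, with $G^0$ comparable to the identity at the center. Suppose that for $k\leq2$ the $k$-th derivatives of $G^0$ and $E$ there are $O(P^k)$ and $O(\eps P^k)$, with $\eps$ small. Then the curvatures of $G$ and $G^0$ differ by $O(\eps P^2)$.
\item[(R3)] For a K\"ahler metric and a nonvanishing holomorphic vector field $U$,
$$R(U,\bar U,v,\bar v)=R(v,\bar v,U,\bar U)\geq|U|^2(-\log|U|^2)_{v\bar v}.$$
\end{itemize}

\begin{lemma}\label{lem:exp}
Let $Q$ be a K\"ahler potential and let $\lambda>0$ satisfy $\lambda|\partial Q|^2<1$, with norms taken in the metric of $Q$. Then $-e^{-\lambda Q}$ is a K\"ahler potential, and its curvature satisfies
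$$R(u,\bar u,v,\bar v)\geq\lambda e^{-\lambda Q}\bigl(R^Q(u,\bar u,v,\bar v)+\lambda|u|^2|v|^2\bigr).$$
\end{lemma}
\begin{proof}
Use normal coordinates for $Q$, and put $a=Q_u$, $b=Q_v$, $D=Q_{uv}-\lambda ab$. Divide the new potential $\phi$ by the value of $\lambda e^{-\lambda Q}$ at the center. Then $\phi_{v\bar v}=|v|^2-\lambda|b|^2$, $\phi_{uv\bar k}=-\lambda(av_k+bu_k+DQ_{\bar k})$, and
$$-\phi_{u\bar uv\bar v}=R^Q+\lambda\bigl(|u|^2|v|^2+|\langle u,v\rangle|^2+|D|^2\bigr)-\lambda^2|av+bu|^2.$$
By \eqref{eq:R}, the curvature equals
\[R^Q+\lambda\bigl(|u|^2|v|^2+|\langle u,v\rangle|^2\bigr)+\frac{\lambda|D+2\lambda ab|^2}{1-\lambda|\partial Q|^2}.\qedhere\]
\end{proof}

The next lemma uses the logarithmic cut-off behind Gromov's local flexibility \cite{Gro86,BH22}.

\begin{lemma}\label{lem:boost}
Let $\Gamma$ be a point or a compact embedded arc, and let $d$ be the distance to $\Gamma$ in smooth tubular coordinates. Let $\psi=O(d^4)$ be smooth. Let $\chi\geq0$ equal $1$ on the support of $\psi$ and vanish near the ends of the arc. Fix a cut-off $\eta$ with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. For large $A$, add
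$$\eta(\log d/\log\eps)\,(\psi-A\chi d^4)$$
to the potential. As $\eps\to0$, this function tends to zero in $C^3$, stays bounded in $C^4$, and lowers the bisectional curvature by at most $o(1)$. On $\Gamma\cap\{\chi=1\}$ the new bisectional curvature is at least $A/C$.
\end{lemma}
\begin{proof}
The derivatives of order $k\geq1$ of the first factor are $o(d^{-k})$. So, up to $o(1)$, the fourth derivatives of the product are $\eta$ times those of $\psi-A\chi d^4$ on $\Gamma$. Along $\Gamma$, the function $d^2$ is strictly plurisubharmonic and $(d^4)_{u\bar uv\bar v}\geq2(d^2)_{u\bar u}(d^2)_{v\bar v}$. Now apply \eqref{eq:R}.
\end{proof}

\subsection{Regularized minima}
Let $\mu(x_1,\dots,x_k)$ be the convolution of $\min_jx_j$ with a fixed even mollifier, supported in $(-\frac12,\frac12)$, in each variable; see \cite[I.5.18]{Dem}. It is nondecreasing, lies between $\min x_j-1$ and $\min x_j$, and increases by $t$ when all entries do. An entry that exceeds the minimum by $1$ or more can be deleted, and may be $+\infty$. The other entries are called \emph{active}. Put $\mu_L=L\mu(\cdot/L)$ for $L\geq1$, with the corresponding notion of active entry.

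When the entries are functions $f_j$, we call $u$ \emph{balanced} if $(f_j)_u$ is the same for all active entries. In that case
\begin{equation}\label{eq:bal}
\mu(f_1,\dots,f_k)_{u\bar u}=\sum\nolimits_j\partial_j\mu\cdot(f_j)_{u\bar u}.
\end{equation}
The same identity holds for any function that increases by $t$ when all its entries do.

\subsection{Two known theorems}
\begin{theorem}[{\cite[IV.3.9]{Kol96}}]\label{thm:free}
A rationally connected projective manifold $X$ of dimension at least three contains a smooth rational curve $C$ with $TX|_C$ ample.
\end{theorem}

\begin{theorem}[{special case of \cite[Theorem 3.2]{For04}}]\label{thm:merg}
Let $S\subset\CC$ be the union of $[0,1]$ and two small closed discs centered at $0$ and $1$. Let $f$ be a map into a complex manifold that is smooth on $[0,1]$ and holomorphic near the discs. For each $k$, $f$ is a limit of maps holomorphic near $S$, uniformly on the discs and in $C^k$ on the segment.
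\end{theorem}

\section{Plates and sinks}\label{sec:sinks}

Consider coordinates $(y,w)\in H\times\Delta$, where $H\subset\CC^{n-1}$ is a domain, identified with $\{w=0\}$. Put $s=-\log|w|^2$ and $s_j=-\log|y_j|^2$. Write tangent vectors as $u=u'+c\,\partial_s$, where $u'\in\CC^{n-1}$ and $\partial_s=-w\partial_w$. For a function $p(y,s)$ set
$$I[p]=\int_s^\infty(t-s)e^{-t-p(y,t)}\,dt,\qquad\text{so that } I[p]_{w\bar w}=e^{-p}.$$
For $b(y,s)$ with $b_s$ and $b_{ss}$ small,
\begin{equation}\label{eq:hat}
|w|^2e^{-b}=I[\hat b],\qquad \hat b:=b-\log\bigl((1+b_s)^2-b_{ss}\bigr).
\end{equation}
We call the chart a \emph{plate} if the metric has a potential $\phi^0+\Phi$ with $\Phi=I[p]$, where $\phi^0$ is smooth, $\phi^0_w=\phi^0_{w\bar w}=0$ on $H$, and $\phi^0|_H$ defines a K\"ahler metric $g_H$. A smooth potential with $\phi_w=0$ on $H$ has this form, with $p$ independent of $s$. The \emph{rescaled frame} at a point $q$ is $(\partial_y,e^{p(q)/2}\partial_w)$.

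\begin{lemma}\label{lem:plate}
Let $\delta=1/100$. Suppose that for $s\geq s_0$ we have $|p|\leq\delta s$, $|p_s|\leq\delta$, and the derivatives of $p$ of order at most four are bounded by $e^{\delta s}$. If $|u'|\leq1$ and $|c|\leq e^{\delta s}$, then for large $s$, in the rescaled frame,
$$R(u)=R^{g_H}(u')\oplus p_{u\bar u}+O(e^{-s/4}).$$
The implied constant depends only on $\phi^0$.
\end{lemma}
\begin{proof}
Use the disc $\zeta\mapsto(y+\zeta u',e^{-c\zeta}w)$ and $G^0=g_H\oplus e^{-p}$. The Hessian of $\phi^0$ is $g_H\oplus0+O(|w|)$. The $(y,s)$-derivatives of $\Phi$ of order at most four are $O(e^{-s-p+4\delta s})$, and $\Phi_{y\bar w}=-\Phi_{ys}/\bar w$. So (R2) applies with $\eps=e^{-s/2+5\delta s}$ and $P=e^{2\delta s}$.
\end{proof}

We will replace $p$ by functions $p_T$ that obey these bounds uniformly and converge locally smoothly to $p$. Then $I[p_T]\to I[p]$ in $C^4$ away from $H$, so the difference can be cut off at a fixed distance from $H$. For large $T$, positivity then needs checking only for large $s$, where Lemma~\ref{lem:plate} applies. At smooth points of $H$ it follows by letting $s\to\infty$.

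\begin{definition}\label{def:sink}
Put $M=1000$. A \emph{sink} is a singular set in a plate, of one of the following two kinds.
\begin{enumerate}
\item A \emph{tame sink of flux at most $\gamma$} is a compact set $K\subset H$, off which the metric is smooth, such that the following hold for large $s$.
\begin{enumerate}
\item $|p_s|,|p_{ss}|\leq\gamma$, and each derivative of $p$ is bounded by a power of $s$.
\item At each $(y,s)$ there is $u$ with $|u'|=1$, $|c|\leq s^C$, $R^{g_H}(u')\geq1/C$ and $p_{u\bar u}\geq1/C$.
\end{enumerate}
\item A \emph{monomial sink of flux $\gamma$} is the origin, when near it
$$\Phi=|w|^2e^{-b_0(y)-\gamma S},\qquad S=\nu(s,Mk_1s_1,\dots,Mk_{n-1}s_{n-1}).$$
Here $b_0$ is smooth and strictly plurisubharmonic, $g_H$ has positive bisectional curvature, and the $k_j$ are positive integers with $k_1\gamma\geq100$. The function $\nu$ is obtained by nesting at most two of the $\mu_L$ and adding constants to the entries. The sink is \emph{elementary} if $k_j=1$ for $j\geq2$.
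\end{enumerate}
A metric is \emph{admissible} if it is smooth, K\"ahler and URC outside finitely many disjoint sinks. All fluxes are assumed smaller than a constant depending only on $n$.
\end{definition}

\begin{lemma}\label{lem:move}
A tame sink of flux at most $\gamma$ can be replaced, inside its plate, by a monomial sink of flux at most $C_n\gamma$.
\end{lemma}
\begin{proof}
Letting $s\to\infty$ in (b) shows that $g_H$ is URC, and that on $H\setminus K$ the metric $g$ has good vectors tangent to $H$. Move the origin to a point of $H\setminus K$, and make the bisectional curvature positive there by Lemma~\ref{lem:boost}. After moving smooth terms into $\phi^0$, we may assume that $p$ is independent of $s$ outside a small compact neighborhood $K'$ of $K$.

\step{Step 1: an auxiliary function.}
Take a compact connected smooth domain in $H$ with $K'\cup\{0\}$ in its interior. Choose a Morse function $f$ on it that is positive inside, is zero and regular on the boundary, and has $0$ as its only local maximum. After a diffeomorphism, the other critical points lie outside $K'$, and at each of them the Levi form of $f$ is positive on some good vector. Without creating critical points, replace the maximum by a pole $\mu(s_1,\dots,s_{n-1})+\mathrm{const}$.

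Let $B$ be the composition of $f$ with an increasing convex function that is very convex on a bounded range and eventually affine of slope $A\geq1$. We arrange $B<-1$ near the boundary and $B\geq3$ on $K'$. Good vectors form open sets. So at each point there is a unit vector $u'$, uniformly good for $g_H$, and also for $g$ outside $K'$, with
$$B_{u'\bar u'}\geq0\quad\text{everywhere},\qquad |B_{u'}|\geq1/C\quad\text{on }K'.$$
Near the pole we take $u'$ radial.

\step{Step 2: the new potential.}
Let $T\to\infty$. Let $\Lambda$ be comparable to a large fixed power of $T$, with $A\Lambda/M$ an integer. Fix $A_1>\max_{K'}B$. Choose a convex function $m$ that vanishes on $(-\infty,-1]$, is affine on $[A_1\Lambda+1,\infty)$, and satisfies
$$m''\geq C_n\gamma\ \text{ on }[0,2],\qquad m''\geq\gamma\Lambda^{-3/2}\ \text{ on }[0,A_1\Lambda].$$
This can be done with $m'\leq C_n'\gamma$ and with bounded higher derivatives. Put
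$$p_T=p\bigl(y,\mu(s,T+1)\bigr)+m(S),\qquad S=\mu_\Lambda(s-T,\Lambda B).$$
Then $p_T=p$ for $s\leq T-1$ and where $B\leq-1$. The new potential is smooth off the origin. The bounds of Lemma~\ref{lem:plate} hold, because $|y|^{-1}\leq Ce^{s/\Lambda}$ wherever the entry $\Lambda B$ is active. There are four cases.
\begin{itemize}
\item Over $K'$ with $s\leq T$, we have added a convex function of $s$. The vector from (b) still works.
\item Over $K'$ with $T\leq s\leq T+2$, we have $(p_T)_{ss}\geq\gamma$, and the other second derivatives are at most $T^C$. Take $u'$ good for $g_H$ and $c=T^{2C}$.
\item Over $K'$ with $s\geq T+2$, take $u'$ from Step 1 and $c=\Lambda B_{u'}$. By \eqref{eq:bal}, $(p_T)_{u\bar u}\geq\Lambda^{1/2}/C-T^C$, which is large.
\item Outside $K'$, take the same $u'$, with $c=\Lambda B_{u'}$ if $\Lambda B$ is active and $c=0$ otherwise. Then $m(S)_{u\bar u}\geq0$.
\end{itemize}

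It remains to match the form \eqref{eq:hat} near the origin. Let $\gamma'$ be the final slope of $m$, and add to $p_T$ the term
$$\chi(y)\Bigl(2\log(1+\gamma')-\log\bigl((1+\gamma'S_s)^2-\gamma'S_{ss}\bigr)\Bigr).$$
Here $\chi$ is a fixed cut-off close to the pole, and $A_1$ is taken so large that $3\leq B\leq A_1$ on the support of $d\chi$. The bracket is bounded, vanishes where $\Lambda B$ is inactive, and is constant along the balanced radial discs. So this term has bounded Levi form along $u$, and that form vanishes except where $m(S)_{u\bar u}\geq\Lambda^{1/2}/C$. By \eqref{eq:hat}, the origin is now a monomial sink of flux $\gamma'$ with all $k_j=A\Lambda/M$.
\end{proof}

\begin{lemma}\label{lem:split}
Given a monomial sink, let $P_2,\dots,P_{n-1}$ be monic polynomials of degrees $k_2,\dots,k_{n-1}$ with simple roots close enough to $0$. Then the sink can be replaced by elementary sinks of the same flux at the points
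$$w=y_1=P_2(y_2)=\dots=P_{n-1}(y_{n-1})=0.$$
\end{lemma}
\begin{proof}
Put $P_1=y_1^{k_1}$, and replace $k_js_j$ by $-\log|P_j(y_j)|^2$ in $S$. As the roots tend to $0$, the change tends to zero smoothly off the origin, so it can be cut off in a small shell. If the $j$-th entry is active, then $|P_j|^{-2}\leq Ce^{s/M}$. Hence Lemma~\ref{lem:plate} applies uniformly inside the shell. Being balanced imposes at most $n-2$ linear conditions on $u'\in\CC^{n-1}$, so there is a balanced $u$ with $|u'|=1$. All entries are pluriharmonic, so \eqref{eq:bal} and \eqref{eq:hat} give $p_{u\bar u}=(b_0)_{u'\bar u'}>0$. Near each new singular point, use $P_j(y_j)$ as the $j$-th coordinate for $j\geq2$.
\end{proof}

\section{A local model}\label{sec:model}

The following model turns a defect of positivity in all $n$ directions into sinks, each of which involves only one direction.

\begin{proposition}\label{prop:model}
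For each small $\gamma>0$ there is an admissible metric on $\CC^n$ whose sinks are tame of flux at most $C_n\gamma$, and whose potential equals $|x|^2-|x|$ for large $|x|$.
\end{proposition}
\begin{proof}
Put $s_k=-\log|x_k|^2$ and $\tau=-\mu(s_1,\dots,s_n)$. We first construct a potential $Q$ on $\{\tau\leq3n\}$ with $|\partial Q|^2\leq C_n$, such that at each smooth point
\begin{equation}\label{eq:semi}
R^Q(u)\geq-\tfrac\lambda2|u|^2g^Q\quad\text{for some }u\neq0.
\end{equation}
Here $\lambda>0$ is fixed, and small in terms of $n$ and $\gamma$.

\step{Step 1: a first potential.}
For $k<n$, let $B_k(\tau)$ vanish for $\tau\leq k-\frac12$, equal $|\tau-k|^{-1}$ near $k$, and be convex on each side of $k$. Let $B_n=+\infty$ for $\tau\leq0$, and let $B_n$ be convex on $(0,\infty)$ and equal to $1/\tau$ near $0$. Let all $B_k$ have slope $-1$ for $\tau\geq n$. For large $L$, choose a convex function $m$ with bounded derivatives such that
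$$m(x)=\gamma x\ \text{ for }x\leq2L,\qquad m'\leq2\gamma,\quad m''\leq\gamma,\qquad m''(x)=x^{-2}\ \text{ for large }x.$$
Set
$$S_k=\mu\bigl(s_k,L+B_k(\tau)\bigr),\qquad \Phi_k=I[m(S_k)],\qquad Q=\sum\nolimits_k\Phi_k,$$
where $I$ acts in the variable $s_k$, with $\tau$ as a parameter. Thus $Q$ is a partial smoothing of the flat cone $\sum|x_k|^{2+2\gamma}/(1+\gamma)^2$. It is smooth off the sets $K_k=\{x_k=0,\ \tau=k\}$, $k<n$, and $\{x_n=0,\ \tau\leq0\}$.

For $\tau\leq-1$ the metric is a product and $R(\partial_n)\geq0$. For $\tau\geq-1$, let $J=\{k:s_k\geq L/5\}$. Locally $\tau$ is independent of $x_k$ for $k\in J$. Define
\begin{equation}\label{eq:u0}
u_0=\sum_kc_kx_k\partial_k,\qquad
c_k=\begin{cases}1,&k\notin J,\\ -B_k'(\tau),&k\in J\text{ and }L+B_k\text{ is active},\\ 0,&\text{otherwise}.\end{cases}
\end{equation}
Then $\tau_{u_0}=1$, $\tau_{u_0\bar u_0}=0$, and $u_0$ is balanced for each $S_k$. So each $m(S_k)$ has nonnegative Levi form along $u_0$. Hence the diagonal metric $G^0=\sum e^{-m(S_k)}|dx_k|^2$ has $R(u_0)\geq0$.

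The Hessian of $Q$ differs from $G^0$ by the terms in which some $\Phi_k$ is differentiated in $\tau$. Such a derivative involves only the range $t\geq\sigma_k-1$ of the integral, where $\sigma_k=\max(s_k,L+B_k)$. So in a frame rescaled to be $G^0$-unitary, these terms and their derivatives along $u_0$ are $O(e^{-\sigma_k/3})$. For $k\in J$, only $\Phi_k$ contributes to the $k$-th row, and the derivatives of $m(S_k)$ are polynomial in $\sigma_k$. For $k\notin J$ those derivatives are bounded. Thus \eqref{eq:R} gives $R^Q(u_0)\geq-o(1)g^Q$ as $L\to\infty$. Since $|u_0|\geq1/C_n$, this proves \eqref{eq:semi} with room to spare. Moreover $|\partial Q|^2\leq\sum|x_k|^2e^{-m(S_k)}+o(1)\leq C_n$.

\step{Step 2: bending.}
The last singular set is not a sink, because the metric induced on $\{x_n=0\}$ has no good vector at some points near the origin. We repair this inside $\{\tau\leq\frac12\}$ by giving the hyperplane a second fundamental form.

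Write $z=e^{L/2}x_1$, $w=x_n$, $s=s_n$ and $S=S_n$. In this region $\Phi_k$ depends only on $x_k$ for $k<n$, and $\Phi_1=\eps f(z)$ with $\eps=e^{-(1+\gamma)L}$. The radial function $a=f_{z\bar z}\geq1$ is independent of $L$ and equals $|z|^{2\gamma}$ for $|z|\geq2$. Its curvature $\mathcal K=-(\log a)_{z\bar z}$ is $O(\gamma)$ and vanishes for $|z|\geq2$. With $r=|z|^2$ and $q=2+r$, define smooth functions $\xi^0,\varphi^0$ by
$$z\xi^0=\int_0^{r}\frac{dr}{aq^2},\qquad z^2\varphi^0=\int_0^{r}a\,z\xi^0\,dr.$$
Then $\xi^0_{\bar z}=1/(aq^2)$ and $\varphi^0_{\bar z}=a\xi^0$. For a constant $\alpha$ we have $\varphi^0=\alpha f_z/z+O(|z|^{-2}\log|z|)$ at infinity, with the corresponding bounds for derivatives.

Let $N=e^{3L/8}$. Cut off the remainder term inside $N/2<|z|<N$, call the result $\varphi$, and put $\xi=\varphi_{\bar z}/a$. For $|z|\geq N$ we then have $\xi=\alpha/z$ and $\varphi=\xi f_z$. Note that $s_1\geq L/5$ when $|z|\leq2N$, so $S$ is independent of $z$ there.

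Let $B_*$ be a convex function of $\log|z|$ that vanishes for $|z|\leq N$, has a simple pole at $|z|=2N$, and is $+\infty$ beyond. For $0<\gamma'\ll\eps$ and large $T$, put
\begin{gather*}
S'=\mu(S,T+B_*),\qquad\kappa=e^{\gamma'(S'-T)},\qquad p=m(S')+2\log\bigl(1+\kappa(1+|z|^2)\bigr),\\
Q_T=\Bigl(\sum_{k<n}\Phi_k+I[p]\Bigr)\circ\Theta+2\eps\re\bigl(\sigma w(\varphi-\xi f_z)\bigr).
\end{gather*}
Here $\eps\sigma^2=e^{-m(T)}$, and $\Theta$ replaces $z$ by $z+\sigma w\xi(z)$. As $T\to\infty$, $Q_T\to Q$ smoothly where $s$ is bounded and on $\{\frac14\leq\tau\leq\frac12\}$. We glue $Q_T$ to $Q$ on the latter set. It remains to check \eqref{eq:semi} for large $s$.

For $|z|\geq N$ the map $\Theta$ is holomorphic and the last term of $Q_T$ vanishes, so we have a plate. For $|z|\leq N$ we have $e^{-p}\geq\sigma^2/C$. Expanding in $\sigma w$ and arguing as in Lemma~\ref{lem:plate}, we find that the metric there is
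\begin{equation}\label{eq:bent}
\eps a|dz+\sigma\xi\,dw|^2+e^{-p}|dw|^2+\sum_{1<k<n}(\Phi_k)_{k\bar k}|dx_k|^2,
\end{equation}
up to relative errors $O(e^{-s/4})$ with two derivatives, uniformly in $T$. The Gauss--Codazzi equations for the subbundle $\CC\partial_z$ give the curvature of the first two terms in the direction $\partial_z$. In a unitary frame it is
$$\begin{pmatrix}\mathcal K+\beta^2&\omega\\ \bar\omega&p_{z\bar z}-\beta^2\end{pmatrix},\qquad
\beta^2=\rho|\xi_{\bar z}|^2,\quad|\omega|=\rho^{-1/2}|\partial_z(\rho\xi_{\bar z})|,\quad\rho=ae^{p-m(T)}.$$
For $|z|\leq N/2$ we have $\beta^2\leq\kappa/q^2$. For $N/2\leq|z|\leq N$, both $\beta^2$ and $\omega$ are $O(LN^{-3})=o(\eps)$ as $L\to\infty$. There are four regions.

\step{Region I: $|z|\leq N$ and $S\geq T-1$.}
Take $u=\partial_z$, so that $|u|^2\geq\eps/2$. Here $\kappa=1-O(\gamma')$ and $p_{z\bar z}\geq2\kappa/q^2$. For $|z|\leq N/2$, the function $\rho\xi_{\bar z}$ would be independent of $z$ if $\kappa$ were $1$, so $\omega=O(\gamma')$. On $|z|\leq2$, the term $\beta^2$ exceeds a positive absolute constant, and hence exceeds $|\mathcal K|$ for small $\gamma$. So the matrix is at least $-o(\eps)$.

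\step{Region II: $|z|\leq N$, $S\leq T-1$ and $\tau\leq-1$.}
Here $S'=s$. At a point with coordinate $z_0$, take
$$U=\partial_w-\sigma\bigl(\xi(z_0)+\xi_z(z_0)(z-z_0)\bigr)\partial_z.$$
For the metric \eqref{eq:bent},
$$(-\log|U|^2)_{v\bar v}=p_{v\bar v}-\beta^2|z_v|^2\geq m''(s)|s_v|^2+(2\kappa/q^2-\beta^2)|z_v|^2.$$
Since $m''(s)=s^{-2}$ absorbs the error in the $s$-direction, (R3) gives \eqref{eq:semi} for $u=U$.

\step{Region III: $\tau\geq-1$ and $T+B_*$ is inactive.}
Take $u=u_0$ from \eqref{eq:u0}. For $|z|\leq2N$ it has no $z$-component, so $\xi$ is constant along it. Both terms of $p$ are increasing convex functions of functions with nonnegative Levi form along $u_0$. Hence $p_{u\bar u}\geq0$.

\step{Region IV: the remaining points, where $|z|\geq N$.}
If $T+B_*$ is inactive, take $u=\partial_z$. Otherwise make $\partial_z$ balanced for $S'$ by adding a multiple of $u_0$ when $L+B_n$ is active, and a multiple of $\partial_s$ when it is not. The coefficients are polynomial in $s$, since $|B_n'|\geq1$. The metric of the hyperplane is flat along these vectors, and again $p_{u\bar u}\geq0$.

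\medskip
We choose $L$, $\gamma'$, the threshold for $s$, and $T$ in this order, and rename the result $Q$. The bending adds only $O(\eps L^2)$ to $|\partial Q|^2$. The singular sets are now $K_1,\dots,K_{n-1}$ and
$$K_n=\{w=0,\ \tau\leq0,\ |z|\geq2N\}.$$
By Lemma~\ref{lem:exp}, $-e^{-\lambda Q}$ is URC off these sets. Near each $K_k$ it is invariant under rotation of the normal coordinate, so it defines a plate. Its function $p$ is that of $Q$ plus $\lambda Q|_H-\log\lambda+O(e^{-s/2})$. The vectors used near $K_k$ have tangential part bounded below and coefficients polynomial in $s$. By Lemmas~\ref{lem:exp} and~\ref{lem:plate}, each $K_k$ is a tame sink of flux at most $C_n\gamma$.

\step{Step 3: the end.}
For $\tau\geq n$ we have $Q=P^{1+\gamma}$, where $P$ is strictly plurisubharmonic on $\CC^n\setminus\{0\}$ and $P(\zeta x)=|\zeta|^2P(x)$. Consider potentials $\Psi(t)$ with $t=\log P$, and put $\ell=\Psi''/\Psi'$. Along a punctured radial line, the tangent bundle splits holomorphically into the radial direction and $\ker\partial t$. The metrics on the summands are $\Psi''$ and $\Psi'$ times flat metrics. So the radial vector is good if $\ell'<0$ and $(\ell+\ell'/\ell)'<0$. Both inequalities follow from
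\begin{equation}\label{eq:ell}
\ell>1,\qquad\ell'<0,\qquad(\log|\ell'|)'>-1.
\end{equation}
Near $t=2n$ our potential has $\ell=(1+\gamma)(1-\lambda e^{(1+\gamma)t})$. It satisfies \eqref{eq:ell}, with $\ell>1+\gamma/2$ and $\ell'=O(\lambda)$. The function $e^t-e^{t/2}$ satisfies \eqref{eq:ell} for large $t$, with $\ell\to1$ and $(\log|\ell'|)'\to-\frac12$. Hence, for small $\eta>0$, we can join the first profile to a translate of the second within \eqref{eq:ell}, in such a way that $\ell'=-\eta$ on an interval of length $1/(C\eta)$.

On that interval, take $t=\log((1-\chi)P+\chi|x|^2)$, where $\chi$ goes from $0$ to $1$ as a function of $\eta\log|x|^2$. Along a radial line, in a homogeneous frame, the Gram matrix is $\Psi'(t)G_1$. The first two logarithmic derivatives of $G_1$ are $O(\eta)$ and $O(\eta^2)$. The radial curvature is therefore $\eta+O(\eta^2)>0$. Finally, a dilation of $\CC^n$ and an affine change of the values of the potential give $|x|^2-|x|$ at infinity.
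\end{proof}

\section{Positivity outside finitely many points}\label{sec:points}

We now superpose many small oscillating perturbations, in the spirit of \cite{Gro86,Loh94}. Rational connectedness is not used here.

\begin{proposition}\label{prop:points}
Let $(X,g)$ be a compact K\"ahler manifold, and let $Z\subset X$ be compact. Suppose that near $Z$ there is a smooth field of complex lines spanned by good vectors. For each $\gamma>0$, the class of $g$ contains an admissible metric that equals $g$ near $Z$ and has only elementary sinks of flux at most $\gamma$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:move} and~\ref{lem:split}, it suffices to obtain tame sinks of arbitrarily small flux.

\step{Step 1: phases.}
Let $U$ be a neighborhood of $Z$ with the line field defined near $\bar U$. Let $\eta=\eta(n)>0$ be small. Stretching a complement of the line field gives an auxiliary Hermitian metric on $X$ and a unit covector $\xi_0$ on $\bar U$, defined up to phase, such that $u\neq0$ is good whenever $|\xi_0(u)|\geq\eta|u|$.

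Cover $X\setminus U$ by small balls of equal radius whose doubles miss $Z$, each double meeting at most $C_n$ others. List each ball $2n-1$ times. Choose successively holomorphic functions $f_j$ on the doubled balls with nearly constant unit differentials. We require $df_j$ to stay at distance at least $1/C_n$ from the span of any $n-1$ or fewer covectors among $\xi_0$ and the earlier $df_i$ on neighboring balls. This is possible because only $C_n$ subspaces must be avoided. Let $\chi_j$ be a cut-off equal to $1$ on the $j$-th ball and supported in its double. Then:
\begin{itemize}
\item any $n$ of the $df_j$ are uniformly independent where they are all defined;
\item on $\bar U$, the common kernel of any $n-1$ or fewer of them contains a uniformly good unit vector;
\item on $X\setminus U$, $\sum_j\chi_j^2|(f_j)_u(f_j)_v|^2\geq|u|^2|v|^2/C$, since $u$ and $v$ each annihilate at most $n-1$ of $2n-1$ covectors.
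\end{itemize}

\step{Step 2: the perturbation.}
Let $r\to0$, $\rho=r^{20n}$ and $\alpha=1/(40n)$. On $\CC/\mathbb Z[i]$, solve $\Delta^2\psi=1-\delta_0$, and add a small multiple of a cut-off of $|\zeta|^{2-2\alpha}$. If $d$ denotes the distance to the lattice, then
$$\Delta^2\psi\geq d^{-2-2\alpha}/C,\qquad|\nabla^k\psi|\leq Cd^{2-k-2\alpha}\quad(k\geq2).$$
Smooth $\psi$ on $\{d<\rho/r\}$ by cutting off its singular part. The upper bounds hold there with $\rho/r$ in place of $d$. For a large fixed $A$, subtract from the potential the function
$$\Psi=Ar^4\sum\nolimits_j\chi_j^2\,\psi(f_j/r-a_j).$$
The set where $f_j/r-a_j$ is within $\rho/r$ of the lattice is the \emph{$j$-th well}. A \emph{crossing} is a point where $n$ of these functions take lattice values.

There are $O(r^{-2n})$ crossings. For random shifts $a_j$, a given crossing is within $r^{n+2}$ of a further well with probability $O(r^{2n+2})$. So we may choose the $a_j$ such that this never happens.

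Expand the $j$-th term of $\Psi_{u\bar uv\bar v}$ in normal coordinates. The part with four derivatives on $\psi$ is a positive multiple of $\chi_j^2\Delta^2\psi\,|(f_j)_u(f_j)_v|^2$. The part with three is $O(r\chi_jd^{-1-2\alpha}|(f_j)_u(f_j)_v|)$. The rest is $O(r^2(\rho/r)^{-2\alpha})=o(1)$. Suppose that $(f_j)_u=0$ for each well containing the point. Then (R1) and Young's inequality show that for unit vectors the new curvature is at least
\begin{equation}\label{eq:wells}
R^g(u,\bar u,v,\bar v)+\frac AC\sum\nolimits_j\chi_j^2|(f_j)_u(f_j)_v|^2-o(1).
\end{equation}
By Step 1, there is a good vector at each point that lies in at most $n-1$ wells. Every other point is within $C\rho$ of a crossing.

\step{Step 3: the crossings.}
Before subtracting $\Psi$, apply Lemma~\ref{lem:boost} at each crossing with $\eps=r^{n+3}$. Step 2 is unaffected, and $g$ now has uniformly positive bisectional curvature within distance $r^{2n+6}$ of each crossing.

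At a crossing, use its $n$ phases as centered coordinates $x$, and let $|x|$ be the norm that $g$ defines at the center. Rescale by $\rho$. On any fixed ball, the perturbed potential is then $|x|^2+o(1)$ in $C^4$, modulo pluriharmonic terms. Fix a large $A_0$. On $|x|\leq A_0$, replace $|x|^2$ by the potential of Proposition~\ref{prop:model}, and cut off the $o(1)$ term in $A_0/2\leq|x|\leq A_0$. The metric is admissible there.

Farther out, in the original scale, this adds the term $-\rho|x|$. We cut it off at $|x|\approx r^{2n+7}$, where it is $C^4$-small. In between, let $u$ be the radial vector $x$, with the coordinates of modulus less than $\rho$ replaced by $0$. Then \eqref{eq:wells} applies to $u$, and $u$ makes an angle $O(1/A_0)$ with $x$. The Hessian of $|x|$ is positive and homogeneous of bidegree $(-\frac12,-\frac12)$. Hence $|x|_{u\bar uv\bar v}\geq|u|^2|v|^2/(C|x|^3)$, and passing to normal coordinates changes this only by lower order terms. So the added term increases the lower bound in (R1), and $u$ is good.
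\end{proof}

\section{Moving sinks along curves}\label{sec:channels}

\begin{definition}
A \emph{channel} is an embedded complex curve $\Sigma$ with a holomorphic line subbundle $V\subset TX|_\Sigma$ such that $V\perp T\Sigma$, and both $TX|_\Sigma$ and $V$ have positive curvature. It \emph{passes through} an elementary sink if these conditions hold off the sink, and near the sink $\Sigma$ is the $y_1$-axis and $V=\CC\partial_w$.
\end{definition}

For a metric $h$ on $TX|_\Sigma$ and a function $p$, let $h_p$ be $e^{-p}h$ on $V$ and $h$ on $V^\perp$. Suppose $(\Sigma,V)$ is a channel for $h$. For small $\eps>0$, the metric $h_p$ is the quotient metric of
$$\bigl(TX|_\Sigma,\ h_{\log(1-\eps)}\bigr)\oplus\bigl(V,\ h/(e^p-1+\eps)\bigr)$$
under addition. Quotients increase curvature. So on a compact part of $\Sigma$ there are $\eps,\eps'>0$ such that $h_p$ has uniformly positive curvature wherever
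\begin{equation}\label{eq:quot}
p\geq-\frac\eps2,\qquad p_{z\bar z}\geq\frac{(1-\eps)|p_z|^2}{e^p-1+\eps}-\eps'.
\end{equation}
Where $\Sigma$ lies in a plate and $V=\CC\partial_w$, the splitting $V\oplus V^\perp$ is holomorphic. There only the curvature of $V$ has to be checked.

\begin{proposition}\label{prop:channel}
Let $g$ be admissible. Let $(\Sigma,V)$ be a channel that passes through an elementary sink of flux $\gamma$ and meets no other sink. The following changes can be made in any neighborhood of $\Sigma$, keeping the metric admissible.
\begin{enumerate}
\item Suppose $\Sigma$ is a disc. Suppose that near another point $o$ it is the $y_2$-axis of a smooth plate centered at $o$, with $V=\CC\partial_w$ and positive bisectional curvature. Then the sink can be replaced by a monomial sink at $o$ of flux at most $C_n\gamma$, with $k_j=1$ for $j\geq3$. Near $o$ the change multiplies $\Phi$ by $e^{-b(y,s)}$, where $b$ is subharmonic on the punctured $y_1$-axis.
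\item Suppose $\Sigma$ is compact and $g|_\Sigma=h_{b^*}$. Here $h$ is a smooth metric for which $(\Sigma,V)$ is a channel, and $b^*$ is supported where $\Sigma$ lies in the plate of the sink with $V=\CC\partial_w$. If $\gamma\leq\gamma_1(\Sigma,V,h)$, the sink can be removed. The constant $\gamma_1>0$ is uniform under small $C^2$ perturbations of $(\Sigma,V,h)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\step{Step 1: the new potential.}
Write $z$ for a local coordinate on $\Sigma$, with $z=y_1$ near the sink. First replace $\gamma S$ by $\gamma S-\kappa\log S$ near the sink, for a small $\kappa>0$. Along balanced vectors this adds $\kappa|S_u|^2S^{-2}(1+O(1/S))\geq0$ to $p_{u\bar u}$, so the hypotheses persist.

In case (1), choose any $b^*$ supported near the sink such that $g|_\Sigma=h_{b^*}$ with $h$ smooth. In both cases $b^*-(\gamma S-\kappa\log S)$ is a smooth function of $z$ near the sink. We use this identity to extend $b^*$ off $\Sigma$. Away from the sink, $b^*$ depends only on $z$.

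Identify a neighborhood of $\Sigma$ smoothly with one in the normal bundle $V\oplus(V^\perp/T\Sigma)$. Denote the components by $(w,y'')$, and let them agree with the plate coordinates near the sink and near $o$. Let $\varrho$ be $|w|_h^2$, corrected by higher order terms so that $\varrho e^{-b^*}=\Phi$ near these points. The potential is then $\phi^0+\varrho e^{-b^*}$, where $\phi^0$ is smooth and has Hessian $h_\infty$ along $\Sigma$.

Put $t=\mu(-\log|w|_h^2,-\log|y''|_h^2)$, and let $T\to\infty$. In case (2), set $x=t/T-1$.

In case (1), use a partition of unity on $\Sigma$ to make $t=\mu_L(s,(s_j)_{j\neq2})$ near $o$. The constant $L$ is fixed in Step 5. Identify $\Sigma$ with the unit disc, with coordinate $\zeta$ centered at $o$, and reparametrize $y_2$ to equal $\zeta$. Choose $A$ with $-A\log|\zeta|^2\geq10$ on the support of $b^*$. Take $TA/M$ integral, and set
$$x=\mu_L(t,-TA\log|\zeta|^2)/T-1.$$

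Let $\chi(x)$ be a cut-off equal to $1$ for $x\leq1$ and to $0$ for $x\geq2$. Let $\theta$ be nondecreasing, zero for $x\leq0$, and a multiple of $e^{-1/x}$ for small $x>0$, with
$$\theta''>0\ \text{ on }(0,3],\qquad\theta(1)\geq\gamma,\qquad\theta''\geq C_n\gamma\ \text{ on }[1,2],\qquad\theta'\leq C_n'\gamma.$$
We specify $\theta$ on $[3,\infty)$ in Steps 4 and 5. The new potential is
$$\phi^0+\varrho e^{-b},\qquad b=T\theta(x)+\chi(x)b^*.$$
It agrees with the old one where $x\leq0$, so we assume $x\geq0$, and hence $t\geq T$. It is smooth at the old sink.

Put $\vartheta=\sum_{k=1}^4|\theta^{(k)}(x)|$, so that $\vartheta\leq C\theta^{3/4}$. We test the curvature on holomorphic discs along which $z$ moves with unit speed and the normal coordinates are multiplied by exponentials. In holomorphic coordinates adapted to $(\Sigma,V)$, the functions $\varrho$ and $e^{-t}$ are homogeneous of degree two in the normal variables, up to relative errors $O(e^{-t/2})$. So the Hessian of $\varrho e^{-b}$ is $e^{-b}$ times a bounded form, and its $VV$-entry is given by \eqref{eq:hat}. Since $b\leq C_n\gamma t$, in the rescaled frame we get
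\begin{equation}\label{eq:tube}
G=h_{\hat b}+E,\qquad E=O(e^{-b/2}\vartheta+e^{-t/4}).
\end{equation}
Where $b^*$ depends on the normal variables, $\vartheta$ must be replaced by $1$ in this bound.

\step{Step 2: where $\chi b^*$ vanishes.}
Let $x$ range over a bounded interval $[0,x_0]$ with $\theta''>0$ on $(0,x_0]$. Let $u$ be $\partial_z$ minus $c$ times the normal Euler field. Take $c=T$, unless the $\zeta$-entry of $x$ is active. In that case choose $c$ so that $u$ is balanced. Then $|x_u|$ is bounded above and below. The normal direction and the differences of the active entries have bounded derivatives along the disc. Hence
$$\hat b=T\theta+O(\vartheta),\qquad\hat b_u=T\theta'x_u+O(\vartheta),\qquad\hat b_{u\bar u}=T\theta''|x_u|^2+O(\vartheta).$$
By (R2), the effect of $E$ on the curvature is at most
$$Ce^{-T\theta/2}\theta^{3/4}(1+T\theta^{3/4})^2+o(1)=o(1).$$

It remains to check \eqref{eq:quot} for $p=\hat b$. For $x\leq T^{-1/10}$, all three quantities above are $o(1)$. For larger $x$, the terms $O(\vartheta)$ are relatively negligible, and it suffices to have
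$$\theta''(e^{T\theta}-1)\geq(1-\eps/2)\,T\theta'^2.$$
This holds for small $x$ because $e^{T\theta}-1\geq T\theta$ and $\theta\theta''/\theta'^2\to1$ as $x\to0$. It holds for the remaining $x$ once $T$ is large. In case (1), $h$ need not be positive on the support of $b^*$. But there $x\geq2$, so $\hat b_{u\bar u}\to\infty$, which suffices in a plate.

\step{Step 3: on the support of $b^*$, with $x\leq2$.}
If $|z|\geq1/T$, then $b^*$ depends only on $z$. Take $u$ as in Step 2, with $c$ a large fixed multiple of $T$.

If $|z|\leq1/T$, take
$$u=\partial_z-c''\sum\nolimits_{j\geq2}y_j\partial_j+c\,\partial_s,$$
where $c=-Mk_1/z$ if the $z$-entry of $S$ is active, and $c=T$ otherwise. If the $w$-entry of $t$ is active, then the entries $Ms_j$, $j\geq2$, of $S$ are inactive, and we set $c''=c$. Otherwise we set $c''=c/M$. Thus $u$ is balanced for $S$, and balanced up to $O(1)$ for $t$. Also $S_u=c$, and $|c|$ is comparable to $T|x_u|$.

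The error $E$ is negligible, for the following reasons. We have $e^{-b^*/2}\leq C|z|^{100}$ wherever the $z$-entry is active. For $|z|\geq1/T$ this factor offsets the derivatives of $b^*$, and the estimate of Step 2 applies. For $|z|\leq1/T$, use (R2) with $P=C|c|$.
\begin{itemize}
\item If the $z$-entry is inactive, then $b\geq T/C$ and $P=CT$.
\item If it is active, then $e^{-t/2}\leq C|z|^{k_1}$. For $x\leq1$ we use $b\geq b^*$. For $1\leq x\leq2$ we use $b\geq\gamma T$ and $|z|^{-2}\leq Ce^{3T/k_1}$, where $k_1\gamma\geq100$.
\end{itemize}

Now consider the curvature of $V$. We have $S\leq4MT$, $b^*\leq C_n\gamma T$ and $|b^*_u|\leq C_n\gamma T|x_u|$. So the terms containing $\chi'$ or $\chi''$ are at most $C_n\gamma T|x_u|^2$. They are absorbed by $\frac12T\theta''|x_u|^2$, by the choice of $\theta$ on $[1,2]$. The curvature of $V$ in the metric $h_{\hat b}$ is therefore at least
$$\frac\chi C-C(1-\chi)+\frac{\chi\kappa|S_u|^2}{2S^2}+\Bigl(\frac12T\theta''-C\vartheta\Bigr)|x_u|^2,$$
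where the third term is kept only for $|z|\leq1/T$. For $x\geq T^{-1/10}$ the last term is positive, and it is large where $\chi<1$. For $x\leq T^{-1/10}$ we have $\vartheta=o(1)$. The last term is then absorbed by the first if $|z|\geq1/T$. If $|z|\leq1/T$ it is absorbed by the third, which is at least $\kappa|x_u|^2/C_n$.

\step{Step 4: conclusion in case (2).}
Make $\theta$ constant on $[4,\infty)$, so that the potential is smooth along $\Sigma$. For $x\geq3$, take $u=\partial_z$. Then $\hat b\geq T/C$, and $\hat b_u$ and $\hat b_{u\bar u}$ are $O(\sup\theta')+o(1)$. The implied constant involves only the $z$-derivatives of $t$, $t_s$ and $t_{ss}$, which are controlled by $C^2$ bounds for $(\Sigma,V,h)$. So \eqref{eq:quot} holds if $\gamma\leq\gamma_1$.

\step{Step 5: conclusion in case (1).}
Choose $x_1\geq3$ so that $\{x\geq x_1\}$ lies in the part of the plate at $o$ where $t=\mu_L(s,(s_j)_{j\neq2})$. For the new sink, take $k_1\geq100/\gamma$ and $k_j=1$ for $j\geq3$. For $j\neq2$, replace $s_j$ in $t$ by $T\sigma_j(s_j/T)$. Here $\sigma_j$ is convex, is the identity up to $x_1+3$, and is affine of slope $Mk_j$ beyond $x_1+4$. This has no effect where $x\leq x_1+1$. Choose $x_2>\max_j\sigma_j(x_1+4)+1$. Let $\theta''>0$ on $(0,x_2)$, and let $\theta$ be affine on $[x_2,\infty)$.

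For $x\geq x_1+1$, take a balanced vector
$$u=\partial_\zeta-\sum\nolimits_{j\neq2}c_jy_j\partial_j+c\,\partial_s,$$
normalized by $x_u=1$ if the $\zeta$-entry is inactive. In the plate, the error caused by $\phi^0$ is $O(|w|)$, where $|w|\leq e^{-Tx/2}$. Also $|w|\leq C|y_j|$ for each active $j$. So the error in \eqref{eq:tube} is $O(e^{-Tx/C})$, while $P\leq CTe^{Cx}$, and it is negligible by (R2).

By \eqref{eq:bal}, $b_{u\bar u}\geq T\theta''|x_u|^2$. The difference $\hat b-b$ is a function of $\theta'(x)$, of $\theta''(x)/T$, and of the differences of the entries. Its derivatives with respect to these differences are $O(1/L)$. So its Levi form along $u$ has two parts.
\begin{itemize}
\item The part coming from $\sigma_j''$ is $O(T|x_u|^2/L)$. It occurs only for $x\leq x_2-1$, where $\theta''$ is bounded below. It is absorbed if $L$ is large.
\item The other part is $O(|x_u|^2\sum_{k=2}^4|\theta^{(k)}|)$. It vanishes for $x\geq x_2$, and is at most $\frac12T\theta''|x_u|^2+o(1)$.
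\end{itemize}
Thus $\hat b_{u\bar u}\geq-o(1)$. The original bisectional curvature near $o$ is positive, so $u$ is good.

The potential is smooth along $\Sigma\setminus\{o\}$, since $t$ is inactive there. The point $o$ is a monomial sink with $k_2=TA/M$ and flux $\theta'(x_2)\in[\gamma,C_n'\gamma]$. On the $y_1$-axis, $b$ is a convex function of $s_1$, and hence subharmonic.
\end{proof}

\section{K\"ahler metrics on rationally connected manifolds}\label{sec:main}

Let $X$ be a rationally connected projective manifold with a fixed K\"ahler class. Choose local potentials $\phi_i$ of a metric in this class, with $\phi_i-\phi_j=2\re h_{ij}$ and $h_{ij}$ holomorphic. Glue the bundles $TX\oplus\cO$, with elements $(v,f_i)$, by the rule $f_i-f_j=v(h_{ij})$. This gives the Atiyah extension
$$0\longrightarrow\cO\longrightarrow\cA\longrightarrow TX\longrightarrow0.$$
The \emph{defect} of $\tilde v=(v,f)\in\cA$ for a metric with potential $\phi$ is $f-v(\phi)$. Suppose a holomorphic section $\tilde v$ over a curve has zero defect. Then $v(\phi)$ is holomorphic on the curve, which means that $v$ is orthogonal to the curve.

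\subsection{A family of compact channels}
Take an embedding $\iota_0:\PP^1\to C_0\subset X$ from Theorem~\ref{thm:free}, with normal bundle $N$. The extension $\cA|_{C_0}$ does not split, because the class has positive degree on $C_0$. So it has no quotient line bundle of nonpositive degree, and it is ample.

Since $N$ has rank at least two, a general section $\tilde v_0$ of $\iota_0^*\cA(-1)$ has nowhere vanishing image in $N(-1)$. It defines a subbundle $V_0\cong\cO(1)$ of both $TX|_{C_0}$ and $N$. The bundles $\iota_0^*TX$ and $\iota_0^*\cA(-1)$ are globally generated. Hence the nearby pairs $(\iota,\tilde v)$ form a complex manifold $\mathcal P$, and evaluation at $0\in\PP^1$ is a submersion $\mathcal P\to\cA$.

Choose a small holomorphic disc $a\mapsto(\iota_a,\tilde v_a)$ in $\mathcal P$ such that $\partial_a\iota_a$ is nowhere zero in $N$ and is not in $V_0$ at $z=0$. The curves $C_a=\iota_a(\PP^1)$ are then disjoint and carry line bundles $V_a$. Near $\iota_0(0)$ there are coordinates $(y,w)$ and a choice of local potential for which
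\begin{equation}\label{eq:chart}
\iota_a(z)=(z,a,0,\dots,0),\qquad\tilde v_a(z)=(\partial_w,0).
\end{equation}
Let $Y$ be the real three-manifold swept out by the $C_a$ with $a$ real and small.

\begin{lemma}\label{lem:defect}
Suppose the defect of $\tilde v_a$ on $Y$ vanishes near $\{z=0\}$. Then it can be cancelled by adding to the potential a function $\psi$ that vanishes near $\{z=0\}\subset Y$ and is small if the defect is. If the defect vanishes on $C_0$, then $\psi$ can be chosen not to change the metric along $C_0$.
\end{lemma}
\begin{proof}
Along $Y$, choose a smooth field of complex hyperplanes $W\supset V_a$, transverse to the curves and containing $\partial_a$ near $z=0$. Then $W\cap TY$ is spanned by a real vector field $e$ with $da(e)=1$. Extend the defect from $V_a$ to a complex linear form $\alpha$ on $W$. Solve $e(\psi)=2\re\alpha(e)$ on $Y$, with $\psi=0$ on $C_0$. Since $W\cap TY=\RR e$, the function $\psi$ extends off $Y$ with $d\psi=2\re\alpha$ on $W$. This cancels the defect.

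If $\alpha=0$ on $C_0$, then $d\psi=0$ there, and the complex Hessian of $\psi$ is a Hermitian form on $N$. It can be cancelled by a function vanishing to second order on $Y$. Indeed, substituting $a-\bar a$ for the coordinate $a$ in a Hermitian form gives such a function, and changes the $(1,1)$-part only by doubling the coefficient of $|a|^2$.
\end{proof}

\begin{lemma}\label{lem:source}
The K\"ahler class contains a metric with the following properties. For small real $a$, the section $\tilde v_a$ has zero defect and $(C_a,V_a)$ is a channel. Near the origin, \eqref{eq:chart} is a smooth plate with positive bisectional curvature.
\end{lemma}
\begin{proof}
We first construct the germ of the potential along $C_0$. Add a function that makes the restriction to $C_0$ a round metric. Then add a function that vanishes on $C_0$ and cancels the defect on $C_0$. Near the origin we take this function to be $-2\re(w\,\phi_w(y,0))$, so that $\phi_w=0$ on $\{w=0\}$.

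Split $N=V_0\oplus N/V_0$ smoothly, using the coordinates near the origin. Give both summands metrics of positive curvature. If the first is multiplied by a small constant, the sum $h_N$ has positive curvature. Add $A|\cdot|^2_{h_N}$ to the potential. As $A\to\infty$, the form becomes positive along $C_0$, and the curvature of $TX|_{C_0}$ tends to that of $TC_0\oplus(N,h_N)$. So $(C_0,V_0)$ is a channel for large $A$. Now apply Lemma~\ref{lem:boost} at the origin, with $d^2=|y|^2+|w|^2$, and then Lemma~\ref{lem:defect}.

Let $\psi$ be the total function added near $C_0$. We globalize it by the gluing argument used in \cite{DP04}. Take a quasi-plurisubharmonic function $\varphi$ on $X$ that is smooth off $C_0$ and tends to $-\infty$ along $C_0$. For small $\eps$ and then large $A'$, the regularized maximum of $\psi-A'$ and $\eps\varphi$ defines a global K\"ahler metric in the class with the required germ.
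\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}[=Theorem~\ref{thm:main}]\label{thm:main'}
Let $X$ be a rationally connected projective manifold of dimension $n\geq3$. Then every K\"ahler class on $X$ contains a uniformly RC-positive K\"ahler metric.
\end{theorem}
\begin{proof}
Start with the metric of Lemma~\ref{lem:source}. Let $\gamma_1$ be the constant of Proposition~\ref{prop:channel}(2) for channels close to $(C_0,V_0)$. Apply Proposition~\ref{prop:points} with $Z=C_0$ and with $\gamma$ so small that $C_n\gamma\leq\gamma_1$. We get an admissible metric with finitely many elementary sinks that is unchanged near $C_0$.

Assign to each sink its own curve $C_a$, with $a$ real and small. We remove one sink by changes near the union of its curve and an arc, away from the other sinks and the other assigned curves. Repeating this proves the theorem. After translating $a$, we may denote the assigned curve by $C_0$.

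\step{Step 1: an arc.}
Choose an embedded arc $\Gamma$ that leaves the sink along the real $y_1$-axis of its plate and arrives at $\iota_0(0)$ along the real $y_2$-axis of \eqref{eq:chart}. Sinks and curves have real codimension at least two, so the arc can avoid them otherwise. Let $\dot\Gamma$ be its $(1,0)$-velocity. We may assume that $\dot\Gamma$ and $\nabla_{\dot\Gamma}\dot\Gamma$ are complex linearly independent, except on initial and final pieces lying in the two hypersurfaces $\{w=0\}$. These hypersurfaces are totally geodesic. Since $n\geq3$, there is a nowhere zero field $v$ along $\Gamma$ that is orthogonal to both vectors and equals $\partial_w$ near the ends. Put $\tilde v=(v,v(\phi))$.

Take coordinates $(\zeta,y'',w)$ that are holomorphic to infinite order along the arc, with $\Gamma=[0,1]$ on the $\zeta$-axis and $v=\partial_w$. Near the ends use the plate coordinates. Extend $\tilde v$ to the $\zeta$-axis in the same almost holomorphic way. On $\Gamma$ its defect $D$ satisfies
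$$D=0,\qquad D_{\bar\zeta}=-\langle v,\dot\Gamma\rangle=0,\qquad D_{\bar\zeta\bar\zeta}=-\langle v,\nabla_{\dot\Gamma}\dot\Gamma\rangle=0.$$
So $D=O(|\operatorname{Im}\zeta|^3)$, and $D$ vanishes near the ends. Apply Lemma~\ref{lem:boost} with
$$\psi=2\re(wD),\qquad d^2=(\operatorname{Im}\zeta)^2+|y''|^2+|w|^2,$$
and with $\chi=1$ off the two axis segments. The metric stays admissible, and the defect now vanishes to infinite order along $\Gamma$. For large $A$, both $TX$ and $\CC v$ have positive curvature along $\Gamma$ in the direction $\dot\Gamma$, because the second fundamental form of $\CC v$ is unchanged there.

\step{Step 2: a channel along the arc.}
By Theorem~\ref{thm:merg}, approximate $\tilde v$ by a holomorphic map $\tilde v'$ into $\cA$. Three small corrections make the new data exact.

First, near the sink, choose coordinates $x'$ close to the old ones and a small holomorphic function $h'$, such that the new curve is the $y_1'$-axis and $\tilde v'=(\partial_{w'},h'_{w'})$. Replace $\phi(x)$ by $\phi(x')+2\re h'$, and cut off the difference in a shell where the metric is smooth.

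Second, at the other end, lift $\tilde v'$ through the submersion $\mathcal P\to\cA$ to a family close to $(\iota_a,\tilde v_a)$. Move the plate in the same way, so that \eqref{eq:chart} holds for the new family. Lemma~\ref{lem:defect} then makes its members with real parameter channels again. We keep the notation $(C_a,V_a)$ for them.

Third, the remaining defect $D'$ on the new curve vanishes near the ends. Its Taylor coefficients along the arc are small, together with any prescribed number of derivatives. By Whitney extension, and a cut-off of the fifth-order remainder, $2\re(wD')$ agrees near the arc with a $C^4$-small function. We add this function to the potential.

A thin simply connected neighborhood $\Sigma$ of the arc in the new curve is now a channel satisfying the hypotheses of Proposition~\ref{prop:channel}(1), with $o=\iota_0(0)$.

\step{Step 3: removing the sink.}
Let $h$ denote the present metric along the curves $C_a$. Proposition~\ref{prop:channel}(1) replaces the sink by a monomial sink at $o$, of flux at most $\gamma_1$ and with $k_j=1$ for $j\geq3$. Apply Lemma~\ref{lem:split} with $P_j=y_j$ for $j\geq3$. Choose the roots of $P_2$ to correspond to distinct real parameters $a_1,\dots,a_{k_2}$ very close to $0$. This produces one elementary sink on each $C_{a_i}$, and near it $C_{a_i}$ is the $y_1$-axis.

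Near these curves, the last two changes only multiplied $\Phi$ by a function of $(y,s)$ inside the plate. So $g|_{C_{a_i}}=h_{b^*}$, with $b^*$ supported in the plate. The bundle $V_{a_i}$ still has positive curvature. In a small ball around $o$ this follows from the formula for a monomial sink. Outside that ball it follows by continuity from $C_0$, on which $b$ is subharmonic. Thus $(C_{a_i},V_{a_i})$ is a channel through the new sink. The curves are disjoint, so Proposition~\ref{prop:channel}(2) removes these sinks one at a time.

When no sinks remain, the metric is smooth, K\"ahler and uniformly RC-positive, and it lies in the given class.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Assume (1). For $n\geq3$, (2) is Theorem~\ref{thm:main'}, and for $n=1$ we take the round metric. For $n=2$ the surface is rational, so it has a K\"ahler metric of positive holomorphic sectional curvature by \cite{Zha26}. That metric is uniformly RC-positive by \cite[Theorem 5.1]{Yan20}.

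Assume (2). Near each point, the curvature has positive trace against $u\otimes\bar u+\eps g^{-1}$, for a good vector $u$ and small $\eps>0$. Patching these tensors by a partition of unity gives the inverse of a metric $\alpha$ as in (3).

Finally, (3) implies (1) by \cite[Theorem 1.7]{LZZ25}, which states that a compact K\"ahler manifold is projective and rationally connected if and only if its tangent bundle has a Hermitian metric of positive mean curvature with respect to some Hermitian metric on $X$.
\end{proof}

\end{document}
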